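\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathfrak A}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\vr}{V_\R}
\newcommand{\NBC}{\operatorname{NBC}}
\newcommand{\res}{\operatornamewithlimits{Res}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\WRT}{\operatorname{WRT}}

\begin{document}
\title[A residue theorem for trigonometric Gauss sums]{A residue theorem for trigonometric Gauss sums and quantum invariants of plumbed manifolds}
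\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper studies finite sums in which a rational trigonometric function is weighted by a quadratic character. A typical one is
\begin{equation}\label{eq:first}
\sum\frac{e^{2\pi i(a^2+ab+b^2)/k}}
{\sin^2\frac{\pi a}k\sin^2\frac{\pi b}k\sin^2\frac{\pi(a+b)}k},
\qquad a,b\in\Z,\ 0<a,b<k,\ a+b\ne k.
\end{equation}
Without the numerator, such sums occur in Verlinde's formula. With it, they occur in the Witten--Reshetikhin--Turaev (WRT) invariants of plumbed 3-manifolds. In both settings one wants to understand the dependence on $k$. This is hard to read off, since the number of terms grows with $k$ and the largest terms lie next to the poles.

Szenes \cite[Theorem 4.2]{Sz03} expressed sums of this kind, for an arbitrary toric arrangement of poles, through iterated residues at the vertices of the arrangement. His theorem has two restrictions. The weight must be a linear character, and the function must satisfy a decay condition, written $\mu\in\Delta_f$.

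Our main result, Theorem \ref{thm:main}, removes both. It evaluates the sum for any rational trigonometric function and any quadratic character. The answer is a finite sum, over the flats of the arrangement, of integrals of iterated residues along explicit affine contours. In families such as \eqref{eq:first}, where the quadratic form is definite, neither the contours nor their number depend on $k$. Szenes' theorem is the case in which only the vertices contribute, and Gauss sum reciprocity is the case of the empty arrangement.

Two other special cases have precedents. For linear characters, Szenes and Vergne developed the method of \cite{Sz03} further in \cite{SV}, and Loizides and Meinrenken \cite{LM} proved a decomposition formula which needs no decay condition. For these characters our formula is a residue version of \cite{LM}, and we claim little beyond a new proof. For quadratic characters in dimension one, formulas of our type go back to Mordell \cite{Mo}, and they underlie the work of Rozansky, Lawrence and Hansen on Seifert manifolds \cite{Ro,LR,Ha05}. The new case is that of a quadratic character and an arbitrary arrangement in higher dimension.

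We borrow the no-broken-circuit residues from \cite{Sz98}. The idea of indexing terms by orthogonal projections of a generic point comes from Paradan \cite{Pa}, Boysal and Vergne \cite{BV}, and \cite{LM}. Wall-crossing formulas related to Step 2 of our proof appear in \cite{BV,ST}. Unlike the proof in \cite{Sz03}, ours uses neither partial fractions nor induction on the arrangement.

There are two consequences for WRT invariants.
\begin{itemize}
\item For every simple, simply connected compact group, the invariants of a negative definite plumbing tree with vertices of arbitrary genus have a complete asymptotic expansion (Theorem \ref{thm:wrt}). Murakami \cite[Theorem 1.2]{Mu} proved this for $SU(2)$ and vertices of genus zero, using false theta functions. In higher rank, expansions were known for lens spaces \cite{HT} and finite order mapping tori \cite{An}. We do not show that the phases in our expansion are Chern--Simons values.
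\item Definiteness cannot be omitted. We exhibit a plumbed manifold whose $SU(2)$ invariant grows like $k^{5/2}\log k$ (Proposition \ref{prop:log}). Hence the asymptotic expansion conjecture is false in its usual form with Puiseux series \cite[Conjecture 1.1]{AHL}.
\end{itemize}

The paper is organized as follows. In \S2 we prove the one identity for iterated residues that we need. The main theorem is stated and proved in \S3, where we also deduce Szenes' theorem from it. The dependence on $k$ and the WRT invariants are treated in \S4.

\section{Central hyperplane arrangements}

\subsection{Notation and conventions}
Let $V$ be the complexification of an $n$-dimensional Euclidean space $\vr$. We extend the inner product bilinearly and use it to identify $V^*$ with $V$. Put $e_w(z)=e^{2\pi i(w,z)}$. For linearly independent real vectors $\ba=(y_1,\dots,y_r)$, let
\[
\Box(\ba)=\Big\{\sum s_jy_j\ \Big|\ 0<s_j<1\Big\},
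\]
and let $|\ba|$ be its $r$-dimensional volume. By convention $\Box(\emptyset)=\{0\}$ and $|\emptyset|=1$.

\subsection{Iterated residues}
Let $Y$ be a finite ordered set of nonzero, pairwise nonproportional real vectors, spanning an $r$-dimensional subspace $N$. Let $\NBC(Y)$ be the set of bases $\ba=(y_1\prec\dots\prec y_r)$ of $N$, taken from $Y$, such that no $y\in Y$ lies in the span of those elements of $\ba$ which come after $y$.

Let $F(u)$ be a meromorphic germ at $0\in N_\C$ with poles on the hyperplanes $(y,u)=0$, $y\in Y$. In the coordinates $x_j=(y_j,u)$, set
\[
\Res_\ba F=\frac{(2\pi i)^r}{|\ba|}\res_{x_1=0}\cdots\res_{x_r=0}F .
\]
For $r=0$ this means $F(0)$. The residue is an integral over a torus $|x_j|=\epsilon_j$ with $1\gg\epsilon_1\gg\dots\gg\epsilon_r$. It depends only on the homogeneous component of $F$ of degree $-r$, and it does not change when the $y_j$ are multiplied by positive numbers.

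For $\bb\in\NBC(Y)$ put $F_\bb=1/\prod_{y\in\bb}(y,u)$, and let $du$ be a constant volume form on $N_\C$. We use two standard facts. First, the forms $F_\bb\,du$ are a basis of the $r$-th cohomology of the complement of the hyperplanes \cite{OT}. Second, by \cite{Sz98},
\begin{equation}\label{eq:dual}
\Res_\ba F_\bb=\delta_{\ba\bb}\,(2\pi i)^r/|\ba|,\qquad \ba,\bb\in\NBC(Y).
\end{equation}

\begin{lem}\label{lem:line}
Let $\xi\in N$ be a unit vector such that $Y'=Y\cap\xi^\perp$ spans $N\cap\xi^\perp$, and let $\ba'\in\NBC(Y')$. Then for every germ $F$ as above,
\[
\sum_{\ba=\ba'\cup\{y\}\in\NBC(Y)}\sign(y,\xi)\,\Res_\ba F
=2\pi i\res_{s=0}\Res_{\ba'}F(s\xi+\cdot\,).
\]
\end{lem}

\begin{proof}
Both sides are periods of the closed form $F\,du$ over cycles in the complement, arbitrarily close to $0$. It therefore suffices to take $F=F_\bb$.

Suppose that fewer than $r-1$ elements of $\bb$ are orthogonal to $\xi$. The left side vanishes by \eqref{eq:dual}. For $s\ne0$ the germ $F_\bb(s\xi+\cdot\,)$ has no component of degree $1-r$, so the right side vanishes too.

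Otherwise $\bb=\bb'\cup\{y\}$ with $\bb'\subset Y'$, and $\bb'\in\NBC(Y')$ directly from the definition. The component of degree $1-r$ is now $F_{\bb'}/(s(y,\xi))$. Since $|\bb|=|\bb'|\,|(y,\xi)|$, both sides equal $\delta_{\ba'\bb'}\sign(y,\xi)(2\pi i)^r/|\bb|$.
\end{proof}

\section{The quadratic case}

\subsection{Toric arrangements and trigonometric Gauss sums}
Fix lattices $\Theta\subset\Gamma\subset\vr$ of rank $n$, and assume that the inner product is rational on $\Gamma$. Let $\Gamma^*\subset\Theta^*$ be the dual lattices and $c_\Gamma$ the covolume of $\Gamma$. A \emph{trigonometric polynomial} is a linear combination of the $e_w$, $w\in\Theta^*$.

Let $\A$ be a $\Theta$-invariant set of hyperplanes $\{(y,z)=c\}$, with $y\in\Gamma^*\setminus0$ and $c\in\C$, consisting of finitely many $\Theta$-orbits. Let $U\subset V$ be its complement. Each orbit is the zero set of a function $1-\varrho e_x$ with $x\in\Theta^*$ primitive and $\varrho\in\C^*$. Let $h$ be the product of these functions, one for each orbit. The \emph{rational trigonometric functions} form the ring $\mathcal R$ of fractions $P/h^m$, with $P$ a trigonometric polynomial.

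Our weight is
\[
\psi=E\,e_t,\qquad E(z)=e^{\pi iq(z,z)},\qquad q\in\R,\ t\in\vr .
\]
We assume that $\psi|_\Gamma$ is $\Theta$-periodic. Equivalently, $q\Theta\subset\Gamma^*$ and $\psi|_\Theta=1$. With $\Lambda=t+\Gamma^*$, this gives
\begin{equation}\label{eq:shift}
(Ee_w)(z+\theta)=(Ee_{w+q\theta})(z),\qquad w\in\Lambda,\ \theta\in\Theta .
\end{equation}
For $f\in\mathcal R$ we wish to compute
\[
Z_f(\psi)=\sum_{\gamma\in(\Gamma\cap U)/\Theta}\psi(\gamma)f(\gamma).
\]
The sums of \cite{Sz03} are those with $q=0$.

\begin{rem}
Every quadratic character of $\Gamma/\Theta$ arises in this way. Indeed, suppose that $\psi:\Gamma/\Theta\to U(1)$ and that $\psi(a+b)/\psi(a)\psi(b)$ is bimultiplicative. Lift this pairing to a rational symmetric matrix in a basis of $\Gamma$, and add a large integer multiple of the identity. Take the result as the inner product, with $q=1$. Then $\psi/E$ is a character of $\Gamma$.
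\end{rem}

A \emph{flat} is a nonempty intersection of hyperplanes of $\A$, including $V$ itself. There are finitely many flats modulo $\Theta$. A \emph{subflat} of a flat $L$ is a flat of codimension one in $L$. We write $L^\circ\subset\vr$ for the real direction space of $L$, and $L^\perp\subset\vr$ for its orthogonal complement.

Choose a normal vector in $\Gamma^*$ for each direction of hyperplanes of $\A$, and order the resulting finite set $Y$. Let $Y_L\subset Y$ consist of the normals of the hyperplanes containing $L$. It spans $L^\perp$. For $\ba\in\NBC(Y_L)$ and a function $F$ on $V$, we write $\Res_\ba F$ for the function $z\mapsto\Res_\ba F(z+\cdot\,)$ on $L$, with the residue taken in $L^\perp_\C$.

\subsection{The main result}
Fix $\kappa>0$, and put
\[
\nu(z)=\kappa\im z-q\re z,\qquad \omega=1+iq/\kappa .
\]
The map $\nu:V\to\vr$ is real linear with kernel $\omega\vr$, and $\nu(L)$ is a translate of $L^\circ$. Since $\nu(H+\theta)=\nu(H)-q\theta$, the real hyperplanes $\nu(H)$, $H\in\A$, form a locally finite family. This family is finite if $q=0$.

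A \emph{pair} $(L,D)$ consists of a flat $L$ and an affine space $D=w+L^\perp$ with $w\in\Lambda$. The lattice $\Theta$ acts on pairs by $(L,D)\mapsto(L+\theta,D-q\theta)$. The stabilizer is trivial if $q\neq0$, and is $\Theta\cap L^\circ$ if $q=0$.

Given a shift vector $\mu\in\vr$, let $\mu_{L,D}$ be the unique point of $D\cap(\mu+\nu(L))$, and define the contour
\[
C_{L,D}=\{z\in L\mid\mu+\nu(z)=\mu_{L,D}\}.
\]
It has the form $z_0+\omega L^\circ$. We set
\[
\int_{C_{L,D}}F=\omega^{\dim L}\int F(z_0+\omega v)\,dv .
\]
Here $dv$ is Euclidean measure, and $v$ runs over $L^\circ$ if $q\ne0$ and over $L^\circ/(\Theta\cap L^\circ)$ if $q=0$. When $L$ is a point, the integral is evaluation at that point.

A \emph{triple} $(L,L',D')$ consists of a pair $(L',D')$, its \emph{upper pair}, and a subflat $L$ of $L'$. Its \emph{lower pair} is $(L,D)$ with $D=D'+L^\perp$. Its \emph{wall} is the real hyperplane $D'-\nu(L)$, whose normal line is $L'^\circ\cap L^\perp$. From the definitions,
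\begin{equation}\label{eq:wall}
\mu\in D'-\nu(L)\iff\mu_{L,D}\in D'\iff C_{L',D'}\cap L\ne\emptyset .
\end{equation}
When these hold, $\mu_{L,D}=\mu_{L',D'}$ and $C_{L',D'}\cap L=C_{L,D}$.

Triples in the same $\Theta$-orbit have the same wall. Modulo $\Theta$ there are finitely many choices of $L\subset L'$. For each of them the normal line contains a nonzero vector of $\Gamma$, whose products with $\Lambda$ lie in one coset of $\Z$. So the walls form a locally finite family. We call $\mu$ \emph{generic} if it lies on no wall.

For $\ba\in\NBC(Y_L)$ and $\lambda\in D$, put
\[
S_\ba[\lambda]=\frac{\sum\{e_w\mid w\in\Lambda,\ w-\lambda\in\Box(\ba)\}}{\prod_{y\in\ba}(1-e_y)} .
\]
If $\mu$ is generic, then by \eqref{eq:wall} no point of $\Lambda$ lies on a facet of the cone $\mu_{L,D}+\R_{\ge0}\ba$. Hence, in the region where $|e_y|<1$ for all $y\in\ba$, the function $S_\ba[\mu_{L,D}]$ is the sum of $e_w$ over the points of $\Lambda$ in this cone. Finally, let
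\[
I_{L,D}(\mu,f)=\sum_{\ba\in\NBC(Y_L)}\int_{C_{L,D}}\Res_\ba\big(E\,f\,S_\ba[\mu_{L,D}]\big).
\]
By \eqref{eq:shift}, this depends only on the $\Theta$-orbit of $(L,D)$.

\begin{thm}\label{thm:main}
For every $f\in\mathcal R$ and every generic $\mu$,
\begin{equation}\label{eq:main}
Z_f(\psi)=\frac1{c_\Gamma}\sum_{(L,D)\bmod\Theta}I_{L,D}(\mu,f).
\end{equation}
The integrals converge absolutely. If $q\ne0$, there are finitely many orbits of pairs. If $q=0$, all but finitely many terms vanish.
\end{thm}

\begin{ex}
Take $\Theta=\A=\Z$, $\Gamma=k^{-1}\Z$, $q=\kappa=2k$, $t=0$, and a small $\mu>0$. There is one vertex, and there are two orbits of pairs with $L=V$. For $f=\sin^{-2}\pi z$ and small $\epsilon>0$ we get
\begin{multline*}
\sum_{a=1}^{k-1}\frac{e^{2\pi ia^2/k}}{\sin^2(\pi a/k)}
=\frac{k^2-1}3-\frac{2ik}\pi\\
+k\int_{\epsilon+e^{\pi i/4}\R}\frac{e^{2\pi ikz^2}}{\sin^2\pi z}\,dz
+(-i)^kk\int_{e^{\pi i/4}\R}\frac{e^{2\pi ikz^2}}{\cos^2\pi z}\,dz .
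\end{multline*}
For \eqref{eq:first}, take $\Theta=\Z^2$, $\Gamma=k^{-1}\Z^2$, $q=k$ and $(z,z)=2(z_1^2+z_1z_2+z_2^2)$. For every $k$, the right side of \eqref{eq:main} then consists of three double integrals, six single integrals and one vertex term.\qed
\end{ex}

\subsection{The proof}
Write $R_\mu(f)$ for the right side of \eqref{eq:main}. We show that it does not depend on $\mu$, and that this alone reduces the theorem to the empty arrangement.

\medskip\noindent\textbf{Step 1.} We first check that $R_\mu(f)$ is well defined. Let $h_L$ be the product of the factors of $h$ which do not vanish identically on $L$. For $z\in L$, let $d_L(z)$ be the minimum of $1$ and the distances from $z$ to the subflats of $L$.

\begin{lem}\label{lem:form}
There are finitely many meromorphic functions $g_l$ on $L$, depending only on $f$ and $L$, such that
\begin{equation}\label{eq:bound}
|g_l(z)|\le C\,d_L(z)^{-m}e^{A|\im z|}
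\end{equation}
for some constants $C,m,A$, and the following holds. Let $\ba\in\NBC(Y_L)$, and let $K=K_0/\prod_{y\in\ba}(y,u)$ with $K_0$ holomorphic at $0\in L^\perp_\C$. Then $\Res_\ba\big(K(u)f(z+u)\big)$ is a linear combination of the $g_l(z)$. The coefficients are linear functions of a fixed finite set of Taylor coefficients of $K_0$.
\end{lem}

\begin{proof}
Write $f=f_0f_1$, where $1/f_0$ is a power of $h/h_L$, and $f_1$ is a trigonometric polynomial divided by a power of $h_L$. The germ $f_0(z+u)$ does not depend on $z\in L$. Only one homogeneous component contributes to the residue, so only Taylor coefficients of $K_0(u)$ and $f_1(z+u)$ of bounded order enter. Take the $g_l$ to be these coefficients of $f_1$. Each is a trigonometric polynomial divided by a power of $h_L$. Thus \eqref{eq:bound} follows from $|1-e^{2\pi is}|\ge c\min(1,\operatorname{dist}(s,\Z))$.
\end{proof}

Fix $w\in\Lambda\cap D$. For $z\in L$ and $u\in L^\perp_\C$, the product $(z,u)$ does not depend on $z$. Therefore neither does $K(u)=(ES_\ba[\lambda])(z+u)/(Ee_w)(z)$. By the lemma, the integrand of $I_{L,D}$ is $Ee_w$ times a combination of the $g_l$.

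Let $\mu$ be generic, and put $b=\mu_{L,D}-\mu$, so that $\nu=b$ on $C_{L,D}$. By \eqref{eq:wall}, $b$ avoids the locally finite family of images under $\nu$ of the subflats of $L$. Hence $d_L$ is bounded below on $C_{L,D}$.

If $q\ne0$, then $|E(z_0+\omega v)|=\exp(-2\pi q^2|v|^2/\kappa+O(|v|))$, so the integral converges. There are finitely many orbits of pairs, because $q(\Theta\cap L^\circ)+(\Gamma^*\cap L^\perp)$ has finite index in $\Gamma^*$.

If $q=0$, the integral is over a compact torus, and we must show that almost all terms vanish. Fix $L$. The images of its subflats cut $\nu(L)$ into finitely many polyhedral chambers. Write $b=b_0+\eta$, with $\eta\in L^\circ$ in the recession cone of the chamber of $b$, and with $b_0$ bounded independently of $D$. As $s\ge0$ grows, $d_L$ remains bounded below on $C_{L,D}+is\eta$, so the contour may be moved there. We have $(w,\eta)=|\eta|^2+(\mu+b_0,\eta)$. By \eqref{eq:bound}, the integrand on the moved contour is
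\[
O\big(\exp(-2\pi s(|\eta|^2-A'|\eta|))\big),
\]
where $A'$ depends only on $f$, $L$ and a bound for $|\mu|$. Letting $s\to\infty$ shows that $I_{L,D}=0$ unless $|\eta|\le A'$. This leaves finitely many $D$, uniformly for bounded $\mu$.

In both cases, Cauchy's theorem shows that $I_{L,D}$ is unchanged as long as $\mu$ meets no wall of a triple having $(L,D)$ as its upper or lower pair.

\medskip\noindent\textbf{Step 2.} We show that $R_\mu(f)$ is independent of the generic vector $\mu$. It suffices to cross a hyperplane $\mathcal W$ which is a wall, at a point $\mu^0$ lying on no other such hyperplane. Let $\xi$ be a unit normal of $\mathcal W$. Put $\mu^\pm=\mu^0\pm\epsilon\xi$, with $\epsilon>0$ so small that the segment $[\mu^-,\mu^+]$ meets no other wall.

Let $\mathcal T$ be the set of triples with wall $\mathcal W$. For $\tau=(L,L',D')\in\mathcal T$, with lower pair $(L,D)$, define
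\begin{gather*}
\Phi=\sum_{\ba'\in\NBC(Y_{L'})}\Res_{\ba'}\big(EfS_{\ba'}[\mu^0_{L',D'}]\big),\\
J_\tau=\int_{z\in C_{L,D}}2\pi i\res_{s=0}\Phi(z+s\xi),
\end{gather*}
where the contour is the one for $\mu^0$. It avoids the subflats of $L$, since otherwise $\mu^0$ would lie on a wall with normal in $L^\circ$, whereas $\xi\in L^\perp$. In the same way, no point of $\Lambda$ lies on a facet of the cone $\mu^0_{L',D'}+\R_{\ge0}\ba'$.

Only the upper and lower pairs of triples in $\mathcal T$ can change their contributions. No pair is of both kinds, since $\xi$ is parallel to the flat of an upper pair and orthogonal to the flat of a lower pair.

(a) Let $(L,D)$ be the lower pair of $\tau=(L,L',D')\in\mathcal T$. Then $\tau$ is unique: $L'=L+\C\xi$, and $D'$ is the hyperplane of $D$ through $\lambda=\mu^0_{L,D}$ orthogonal to $\xi$. Along the segment the contour does not move, while $\mu^\pm_{L,D}=\lambda\pm\epsilon\xi$.

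Consider the points of $\Lambda$ in the cone spanned by $\ba$ with this moving apex. A facet can pass through such a point only if it is orthogonal to $\xi$, as otherwise the segment would meet another wall. So $S_\ba$ is unchanged unless $\ba=\ba'\cup\{y\}$ with $\ba'\subset\xi^\perp$. In that case $\ba'\in\NBC(Y_{L'})$, since $Y_{L'}=Y_L\cap\xi^\perp$. The cone loses the points of $\Lambda\cap(\lambda+\R_{>0}\ba')$ if $(y,\xi)>0$, and gains them if $(y,\xi)<0$. Thus
\[
S_\ba[\lambda+\epsilon\xi]-S_\ba[\lambda-\epsilon\xi]=-\sign(y,\xi)\,S_{\ba'}[\lambda].
\]
Recall that $\lambda=\mu^0_{L',D'}$. Applying Lemma \ref{lem:line} at each point of $C_{L,D}$, we get
\begin{equation}\label{eq:lower}
I_{L,D}(\mu^+,f)-I_{L,D}(\mu^-,f)=-J_\tau .
\end{equation}

(b) Let $(L',D')$ be the upper pair of a triple in $\mathcal T$. Now $\mu_{L',D'}$ does not move, so the integrand is $\Phi$ throughout. The contour for $\mu^\pm$ is the contour for $\mu^0$ translated by $\mp i\epsilon\xi/\kappa$. Put $M=L'^\circ\cap\xi^\perp$, choose $z_0$ on the contour for $\mu^0$, and set
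\[
\varphi(s)=\int_{z_0+s\xi+\omega M}\Phi .
\]
If $q=0$, this integral is taken modulo $\Theta\cap M$. We consider $\varphi$ on the strip bounded by the lines $\omega\R\mp i\epsilon/\kappa$.

By \eqref{eq:wall}, the subflats of $L'$ met by these contours are exactly the $L$ with $\tau=(L,L',D')\in\mathcal T$. All others stay at a positive distance. Each such $L$ has the form $z_0+s_L\xi+M_\C$ with $s_L\in\omega\R$. So $\varphi$ is meromorphic on the strip, with poles only at the points $s_L$, and $2\pi i\Res_{s_L}\varphi=J_\tau$.

If $q\ne0$, then $I_{L',D'}(\mu^\pm,f)$ is the integral of $\varphi$ along $\omega\R\mp i\epsilon/\kappa$. There are finitely many $s_L$, since each $\Theta$-orbit in $\A$ contains at most one $H$ with $\nu(z_0)\in\nu(H)$. Moreover, $\varphi$ has Gaussian decay along the strip. If $q=0$, then $\varphi$ is periodic under the group $(\xi,\Theta\cap L'^\circ)\subset\R$, and $I_{L',D'}(\mu^\pm,f)$ is the integral over one period. The residue theorem, on the strip or on the cylinder, gives
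\begin{equation}\label{eq:upper}
I_{L',D'}(\mu^+,f)-I_{L',D'}(\mu^-,f)=\sum_\tau J_\tau .
\end{equation}
Here $\tau$ runs over the triples in $\mathcal T$ with upper pair $(L',D')$, modulo the stabilizer of this pair.

By \eqref{eq:lower} and Step 1, only finitely many orbits in $\mathcal T$ have $J_\tau\ne0$. When we sum over the orbits of pairs, each orbit in $\mathcal T$ occurs once in \eqref{eq:lower} and once in \eqref{eq:upper}, with opposite signs. Hence $R_{\mu^+}(f)=R_{\mu^-}(f)$. From now on we write $R(f)$.

\medskip\noindent\textbf{Step 3.} For $w\in\Gamma^*$ we have $e_wS_\ba[\lambda]=S_\ba[\lambda+w]$, and therefore
\[
I_{L,D}(\mu,e_wf)=I_{L,D+w}(\mu+w,f).
\]
By Step 2, $R(e_wf)=R(f)$. So $R$ vanishes on the ideal $\mathcal I\subset\mathcal R$ generated by the functions $1-e_w$, $w\in\Gamma^*$. Clearly $f\mapsto Z_f(\psi)$ vanishes on $\mathcal I$ too.

The quotient of the ring of trigonometric polynomials by these functions is $\C[\Theta^*/\Gamma^*]$, the ring of all functions on $\Gamma/\Theta$. Inverting $h$, we find that $\mathcal R/\mathcal I$ is the ring of all functions on $(\Gamma\cap U)/\Theta$. Consequently every $f\in\mathcal R$ is congruent modulo $\mathcal I$ to some $hP$, where $P$ is a trigonometric polynomial. We may therefore assume that $f=hP$.

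Let $L\ne V$ and $z\in L$. The germ $S_\ba[\lambda](z+u)$ has at most simple poles, along the hyperplanes $(y,u)=0$, $y\in\ba$. The germ $h(z+u)$ vanishes on all of these. So $EfS_\ba[\lambda]$ is holomorphic there, and $I_{L,D}=0$. Also, $f$ vanishes at the points of $\Gamma\setminus U$. It remains to prove that, for every trigonometric polynomial $f$,
\begin{equation}\label{eq:empty}
\sum_{\gamma\in\Gamma/\Theta}\psi(\gamma)f(\gamma)
=\frac1{c_\Gamma}\sum_{w\in\Lambda/q\Theta}\int_{\omega\vr}Efe_w .
\end{equation}
We have moved the contours to the origin, as the integrands are entire.

\medskip\noindent\textbf{Step 4.} For $q=0$, identity \eqref{eq:empty} is the orthogonality of characters. For $q\ne0$ it is the classical reciprocity formula for Gauss sums, whose proof we recall.

Choose $\chi\in C_c^\infty(\vr)$ with $\sum_{\theta\in\Theta}\chi(x-\theta)=1$. The left side of \eqref{eq:empty} is $\sum_{\gamma\in\Gamma}(\chi\psi f)(\gamma)$. By Poisson summation, this equals $c_\Gamma^{-1}\sum_{w\in\Lambda}\int_{\vr}\chi Efe_w$. By \eqref{eq:shift}, the coset $w+q\Theta$ contributes
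\[
\frac1{c_\Gamma}\lim_{B\to\infty}\int_{\vr}\sum_{|\theta|\le B}\chi(x-\theta)\,(Efe_w)(x)\,dx .
\]
These cutoff functions have uniformly bounded derivatives and equal $1$ on balls exhausting $\vr$. Integration by parts shows that the limit is the Fresnel integral of $Efe_w$, which equals its integral over $\omega\vr$. This completes the proof of Theorem \ref{thm:main}.\qed

\subsection{The linear case}
Let $q=0$, and suppose that $\A$ has a vertex, that is, a flat of dimension zero. By \cite[Proposition 4.1]{Sz03}, the condition $\mu\in\Delta_f$ means the following. The function $f$ is a linear combination of fractions $e_w/\prod_j(1-\varrho_je_{x_j})$ with a common denominator, made of factors of $h$ with repetitions allowed. The $x_j$ span $\vr$, and each $\mu+w$ has the form $\sum s_jx_j$ with $0<s_j<1$. A vector is \emph{special} if it lies in a $\Gamma^*$-translate of a hyperplane spanned by elements of $Y$.

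\begin{cor}[{\cite[Theorem 4.2]{Sz03}}]
If $\mu\in\Delta_f$ and $t-\mu$ is not special, then
\[
Z_f(\psi)=\frac1{c_\Gamma}\sum_{p\bmod\Theta}\ \sum_{\ba\in\NBC(Y_p)}\Res_\ba\big(fS_\ba[\mu]\big)(p),
\]
where $p$ runs over the vertices.
\end{cor}

Since $c_\Gamma|\ba|=[\Gamma^*:\Z\ba]$, the right side is $(-1)^n\widetilde{\mathrm{CT}}_{\mu,\tau}(f)$ in the notation of \cite{Sz03}. The sign is absent from the statement of Theorem 4.2 in the arXiv version, but is present where that theorem is applied to Verlinde's formula.

\begin{proof}
The hypotheses are open and the right side is locally constant in $\mu$. So we may assume that $\mu$ lies on none of the hyperplanes $D'+L^\circ$ attached to triples.

For a pair with $\dim L>0$, let $\beta\in L^\circ$ be the orthogonal projection of $D-\mu$. If $\xi\in L^\circ$ is the unit normal of a subflat of $L$, then $|(\xi,\beta)|$ is bounded below by a positive constant independent of the pair. As $L$ has subflats, $\beta\ne0$. On $C_{L,D}$ we have $\im z=\beta/\kappa+O(1)$, while the values of $(\xi,\im z)$ on the subflats lie in a fixed finite set. Hence, for all small $\kappa$, the vector $\mu$ is generic, and the contours $C_{L,D}+is\beta$, $s\ge0$, keep a positive distance from the subflats.

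Write $\Res_\ba$ as an integral over a fixed small torus. We then integrate over a set at a positive distance from $\A$. There $e_\mu f$ is bounded, because each factor $e_{s_jx_j}/(1-\varrho_je_{x_j})$ is. Every $w\in D$ has $(w-\mu,\beta)=|\beta|^2$, so $S_\ba[\mu_{L,D}]/e_\mu=O(e^{-2\pi s|\beta|^2})$. Letting $s\to\infty$ gives $I_{L,D}=0$.

At a vertex, $\mu_{p,\vr}=\mu+\kappa\im p$. For small $\kappa$ this gives the same function $S_\ba$ as $\mu$ does.
\end{proof}

\section{Quantum invariants of plumbed manifolds}

\subsection{Dependence on the level}
Let $q\ne0$, and suppose that the constants $c$ defining the hyperplanes of $\A$ are rational. For integers $k\ge1$, consider
\[
Z_k=\sum_{\gamma\in(k^{-1}\Gamma\cap U)/\Theta}\psi(\gamma)^kf(\gamma).
\]
For each pair $(L,D)$ there is a unique real point $x\in L$ with $-qx\in D$. For every $w\in\Lambda\cap D$, it is the critical point on $L$ of $\frac q2(z,z)+(w,z)$. Let $\mathcal P\subset\R/\Z$ be the set of all these critical values. The data $q,t,x$ are rational, and by \eqref{eq:shift} pairs in the same orbit give the same values. So $\mathcal P$ is a finite subset of $\Q/\Z$.

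\begin{thm}\label{thm:asym}
There is an exact decomposition
\[
Z_k=\sum_{\phi\in\mathcal P}e^{2\pi ik\phi}Z_\phi(k),
\]
in which each $Z_\phi(k)$ is a finite sum of terms $k^j\int_{\eta+\omega L^\circ}E^kg$. The integers $j$, the contours and the meromorphic functions $g$ do not depend on $k$. As $k\to\infty$, each $Z_\phi(k)$ has an asymptotic expansion in $\C((k^{-1/2}))$.
\end{thm}

\begin{proof}
Choose $\mu$ so that $s\mu$ is generic for $0<s\le1$. This is possible because the walls are locally finite. Apply Theorem \ref{thm:main} with $\Gamma,q,t,\kappa,\mu,Y$ replaced by $k^{-1}\Gamma,kq,kt,k\kappa,k\mu,kY$. The pairs become $(L,kD)$ and the contours do not change, so
\[
Z_k=\frac{k^n}{c_\Gamma}\sum_{(L,D)\bmod\Theta}\ \sum_{\ba}\int_{C_{L,D}}
\Res_\ba\big(E(z)^kf(z)\,S_\ba[\mu_{L,D}](kz)\big).
\]
Here $C_{L,D}=x+\eta+\omega L^\circ$, where $\eta$ is the orthogonal projection of $\mu/q$ to $L^\circ$.

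Write $z=x+v+u$ with $v\in L^\circ_\C$ and $u\in L^\perp_\C$. Since $qx+w\in L^\perp$ for $w\in D$, the monomial $e_w$ in the numerator of $S_\ba$ contributes
\[
(Ee_w)(x)^k\,E(v)^k\,f(x+v+u)\,
\frac{e^{2\pi ik(qx+w,u)}E(u)^k}{\prod_{y\in\ba}\big(1-\zeta_y^k\,e_y(u)^k\big)},
\]
where $\zeta_y=e_y(x)$ is a root of unity. Apply Lemma \ref{lem:form} with $K$ equal to the last fraction. The Taylor coefficients of $K_0$ are Laurent polynomials in $k$, whose coefficients depend only on the tuple $(\zeta_y^k)$. This tuple takes finitely many values, so the dependence can be written as a polynomial in the $\zeta_y^k$. Multiplying $(Ee_w)(x)^k$ by $\zeta_y^k$ replaces $w$ by $w+y\in\Lambda\cap D$. This proves the decomposition, with $g(v)=g_l(x+v)$.

Put $d=\dim L$. By the choice of $\mu$, we may move $\eta$ to $\eta/\sqrt k$ without meeting a pole. Rescaling gives
\[
\int_{\eta+\omega L^\circ}E^kg=k^{-d/2}\int_{\eta+\omega L^\circ}E(v)\,g(v/\sqrt k)\,dv .
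\]
On this contour $d_L(x+v/\sqrt k)\ge c/\sqrt k$. By \eqref{eq:bound} and the decay of $E$, the region $|v|>k^{1/4}$ contributes $O(e^{-c'\sqrt k})$.

Near the origin $g=\tilde g/p$. Here $\tilde g$ is holomorphic, and $p$ is a product of $m$ linear forms defining subflats through $x$, with repetitions allowed. The modulus of $p$ is bounded below on $\eta+\omega L^\circ$. Let $\tilde g_j$ be the Taylor component of $\tilde g$ of degree $j$. Taylor's formula with remainder on $|v|\le k^{1/4}$ now yields
\[
\int_{\eta+\omega L^\circ}E^kg\ \sim\ \sum_{j\ge0}k^{(m-d-j)/2}\int_{\eta+\omega L^\circ}\frac{E\,\tilde g_j}{p}.\qedhere
\]
\end{proof}

\subsection{The surgery formula}
Let $G$ be a simple, simply connected compact group, with Weyl group $W$ and dual Coxeter number $h^\vee$. Let $\rho$ be the half sum of the positive roots and $N_+$ their number. We identify the Cartan subalgebra with its dual by the basic inner product $\langle\,,\rangle$. The coroot lattice $Q^\vee$ is then an even lattice, whose dual is the weight lattice $\mathsf P$.

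Let $k>h^\vee$ be the shifted level. Let $\mathsf P_k$ be the set of strictly dominant weights whose product with the highest root is less than $k$. Put $\delta(x)=\prod_{\alpha>0}2\sin\pi\langle\alpha,x\rangle$ and
\begin{gather*}
\mathsf S_{\lambda\lambda'}=\frac{i^{N_+}}{|\mathsf P/kQ^\vee|^{1/2}}
\sum_{\mathsf w\in W}\sign(\mathsf w)e^{-2\pi i\langle\mathsf w\lambda,\lambda'\rangle/k},\\
\mathsf T_\lambda=e^{\pi i(\langle\lambda,\lambda\rangle-\langle\rho,\rho\rangle)/k}.
\end{gather*}
In particular, $\mathsf S_{\rho\lambda}=|\mathsf P/kQ^\vee|^{-1/2}\delta(\lambda/k)$.

Consider a tree with vertices $j=1,\dots,N$, where vertex $j$ has valency $d_j$, genus $g_j$ and Euler number $m_j$. Plumbing the corresponding circle bundles gives a closed oriented 3-manifold $X$. Let $\sigma$ be the signature of the plumbing form $\sum m_js_j^2+2\sum_{jj'}s_js_{j'}$, where $jj'$ runs over the edges. In the normalization $\WRT_k(S^2\times S^1)=1$, the standard formula for the invariant is
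\begin{multline}\label{eq:wrt}
\WRT_k(X)=e^{-\frac{\pi i}4\sigma(1-h^\vee/k)\dim G}\\
\times\sum_{\lambda\in\mathsf P_k^N}\ \prod_j\mathsf T_{\lambda_j}^{m_j}\,\mathsf S_{\rho\lambda_j}^{2-2g_j-d_j}\prod_{jj'}\mathsf S_{\lambda_j\lambda_{j'}} ;
\end{multline}
see \cite[\S X.9]{Tu}, \cite{Ha01} and \cite[\S3.2]{NPQ}.

\begin{thm}\label{thm:wrt}
If the plumbing form is negative definite, there are a finite set $\mathcal P\subset\Q/\Z$ and series $W_\phi\in\C((k^{-1/2}))$ such that
\[
\WRT_k(X)\sim\sum_{\phi\in\mathcal P}e^{2\pi ik\phi}\,W_\phi(k),\qquad k\to\infty .
\]
\end{thm}

\begin{proof}
The summand of \eqref{eq:wrt} is invariant under $W\ltimes kQ^\vee$ in each $\lambda_j$, because the sign produced by a vertex factor cancels the signs produced by its $d_j$ edges. The set $\mathsf P_k$ represents the orbits in $\mathsf P$ on which $\delta(\lambda/k)\ne0$, and these orbits are free. After dividing by $|W|^N$, we may thus sum over $x=\lambda/k\in(k^{-1}\Gamma\cap U)/\Theta$. Here $\Gamma=\mathsf P^N$ and $\Theta=(Q^\vee)^N$, and $\A$ consists of the hyperplanes $\langle\alpha,x_j\rangle\in\Z$.

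Expand the Weyl sum on every edge. Each choice of elements $\mathsf w_{jj'}$ gives a sum $Z_k$ with $f=\prod_j\delta(x_j)^{2-2g_j-d_j}\in\mathcal R$ and $\psi=e^{\pi iB}$, where
\begin{align*}
B(x)&=\sum_jm_j|x_j|^2-2\sum_{jj'}\langle\mathsf w_{jj'}x_j,x_{j'}\rangle\\
&\le\sum_jm_j|x_j|^2+2\sum_{jj'}|x_j||x_{j'}| .
\end{align*}
So $B$ is negative definite. It is rational on $\Gamma$, and $\psi|_\Gamma$ is $\Theta$-periodic because $Q^\vee$ is even and dual to $\mathsf P$. Theorem \ref{thm:asym} applies, with inner product $-B$, $q=-1$ and $t=0$. The remaining factors are constants, powers of $k^{1/2}$, and exponentials of constant multiples of $1/k$.
\end{proof}

A Seifert manifold with orientable base and nonzero Euler number is a negative definite plumbing for one of its two orientations \cite{NR}. Reversing the orientation conjugates the invariant. So the theorem covers all these manifolds, for every $G$.

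\subsection{The role of definiteness}
The following example shows that Theorems \ref{thm:asym} and \ref{thm:wrt} both fail for indefinite forms.

\begin{prop}\label{prop:log}
Let $G=SU(2)$, and let $X$ be the plumbing on two adjacent vertices, each of genus $1$ and Euler number $0$. Then
\[
\WRT_k(X)=\sqrt{\frac k2}\sum_{\substack{0<a<k\\ a\text{ odd}}}\frac{k-a}{\sin(\pi a/k)}
=\frac{k^{5/2}\log k}{2\sqrt2\,\pi}+O(k^{5/2}).
\]
In particular, $\WRT_k(X)$ has no asymptotic expansion as a finite sum of terms $e^{2\pi ik\phi}W_\phi(k)$ with $\phi\in\R$ and $W_\phi$ a Puiseux series in $1/k$.
\end{prop}

\begin{proof}
Here $\sigma=0$ and $\mathsf S_{ab}=\sqrt{2/k}\,\sin(\pi ab/k)$ for $0<a,b<k$. Formula \eqref{eq:wrt} gives $\WRT_k(X)=\sqrt{k/2}\,\Sigma_k$, with
\[
\Sigma_k=\sum_{0<a,b<k}\frac{\sin(\pi ab/k)}{\sin(\pi a/k)\sin(\pi b/k)} .
\]
For even $a$, the sum over $b$ vanishes by the symmetry $b\mapsto k-b$. For odd $a$,
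\[
\sum_{b=1}^{k-1}\frac{\sin(\pi ab/k)}{\sin(\pi b/k)}
=\sum_{|l|\le(a-1)/2}\ \sum_{b=1}^{k-1}e^{2\pi ilb/k}=k-a .
\]
This proves the first equality. The function $(1-s)/\sin\pi s-1/(\pi s)$ is bounded on $(0,1)$, so
\[
\Sigma_k=\sum_{\substack{0<a<k\\ a\text{ odd}}}\Big(\frac{k^2}{\pi a}+O(k)\Big)=\frac{k^2\log k}{2\pi}+O(k^2).
\]

Suppose there were an expansion of the stated kind, with the $\phi$ distinct modulo $\Z$. It cannot be zero, so it has a largest exponent $d$. The coefficient of $k^d$ is a nonzero finite combination of the sequences $e^{2\pi ik\phi}$, which is bounded and has positive mean square. Hence $0<\limsup k^{-d}|\WRT_k(X)|<\infty$. No exponent $d$ has this property.
\end{proof}

Normalizing by $\WRT_k(S^3)=1$ instead divides the invariant by $\sqrt{2/k}\,\sin(\pi/k)$, which does not remove the logarithm. Note also that $4i\Sigma_k$ is the sum $Z_k$ for
\[
\Theta=\Z^2,\qquad\Gamma=\tfrac12\Z^2,\qquad\psi=e^{4\pi iz_1z_2},\qquad f=\frac1{\sin2\pi z_1\sin2\pi z_2}.
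\]
Thus, although Theorem \ref{thm:main} evaluates each individual sum with a quadratic character, a formula of the shape given in Theorem \ref{thm:asym}, uniform in $k$, cannot exist for general indefinite forms.

\begin{thebibliography}{99}

\bibitem{An} J. E. Andersen, \emph{The Witten--Reshetikhin--Turaev invariants of finite order mapping tori I}, J. Reine Angew. Math. \textbf{681} (2013), 1--38.

\bibitem{AHL} J. E. Andersen, L. Han, Y. Li, W. E. Misteg{\aa}rd, D. Sauzin, S. Sun, \emph{A proof of Witten's asymptotic expansion conjecture for WRT invariants of Seifert fibered homology spheres}, arXiv:2510.10678.

\bibitem{BV} A. Boysal, M. Vergne, \emph{Multiple Bernoulli series, an Euler--MacLaurin formula, and wall crossings}, Ann. Inst. Fourier \textbf{62} (2012), 821--858.

\bibitem{Ha01} S. K. Hansen, \emph{Reshetikhin--Turaev invariants of Seifert 3-manifolds and a rational surgery formula}, Algebr. Geom. Topol. \textbf{1} (2001), 627--686.

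\bibitem{Ha05} S. K. Hansen, \emph{Analytic asymptotic expansions of the Reshetikhin--Turaev invariants of Seifert 3-manifolds for $SU(2)$}, arXiv:math/0510549.

\bibitem{HT} S. K. Hansen, T. Takata, \emph{Reshetikhin--Turaev invariants of Seifert 3-manifolds for classical simple Lie algebras, and their asymptotic expansions}, arXiv:math/0209403.

\bibitem{LR} R. Lawrence, L. Rozansky, \emph{Witten--Reshetikhin--Turaev invariants of Seifert manifolds}, Comm. Math. Phys. \textbf{205} (1999), 287--314.

\bibitem{LM} Y. Loizides, E. Meinrenken, \emph{The decomposition formula for Verlinde sums}, Ann. Inst. Fourier \textbf{72} (2022); arXiv:1803.06684.

\bibitem{Mo} L. J. Mordell, \emph{The definite integral $\int_{-\infty}^\infty\frac{e^{ax^2+bx}}{e^{cx}+d}\,dx$ and the analytic theory of numbers}, Acta Math. \textbf{61} (1933), 323--360.

\bibitem{Mu} Y. Murakami, \emph{A framework for proving quantum modularity: Application to Witten's asymptotic expansion conjecture}, arXiv:2508.21710.

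\bibitem{NR} W. D. Neumann, F. Raymond, \emph{Seifert manifolds, plumbing, $\mu$-invariant and orientation reversing maps}, Lecture Notes in Math. \textbf{664}, Springer, 1978, 163--196.

\bibitem{NPQ} T. Nicosanti, P. Putrov, J. Quenta-Raygada, \emph{Approximating $SU(2)$ Chern--Simons theory by finite group gauge theories}, arXiv:2512.11704.

\bibitem{OT} P. Orlik, H. Terao, \emph{Arrangements of hyperplanes}, Springer, 1992.

\bibitem{Pa} P.-E. Paradan, \emph{Wall-crossing formulas in Hamiltonian geometry}, Progr. Math. \textbf{292}, Birkh\"auser, 2011, 295--343.

\bibitem{Ro} L. Rozansky, \emph{Residue formulas for the large $k$ asymptotics of Witten's invariants of Seifert manifolds. The case of $SU(2)$}, arXiv:hep-th/9412075.

\bibitem{Sz98} A. Szenes, \emph{Iterated residues and multiple Bernoulli polynomials}, Internat. Math. Res. Notices 1998, no. 18, 937--956.

\bibitem{Sz03} A. Szenes, \emph{A residue theorem for rational trigonometric sums and Verlinde's formula}, Duke Math. J. \textbf{118} (2003), 189--227. Numbering follows arXiv:math/0109038.

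\bibitem{ST} A. Szenes, O. Trapeznikova, \emph{The parabolic Verlinde formula: iterated residues and wall-crossings}, arXiv:2112.15149.

\bibitem{SV} A. Szenes, M. Vergne, \emph{Residue formulae for vector partitions and Euler--MacLaurin sums}, Adv. in Appl. Math. \textbf{30} (2003), 295--342.

\bibitem{Tu} V. G. Turaev, \emph{Quantum invariants of knots and 3-manifolds}, de Gruyter, 1994.

\end{thebibliography}
\end{document}
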